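\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bD}{\mathbf D}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}

\begin{document}
\title[Non-isentropic flows with damping in physical vacuum]{Schwarzschild's Criterion and Global Stability of Self-similar Non-isentropic Flows with Damping in Physical Vacuum}
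\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the physical vacuum free boundary problem for the non-isentropic compressible Euler equations with damping, in every dimension $n\ge2$, for every $\gamma>1$, and without symmetry. With variable entropy, the Barenblatt solution is replaced by an infinite-dimensional family of self-similar solutions of Darcy's law. We prove that a member of this family is nonlinearly stable if and only if it satisfies the strict Schwarzschild criterion up to the vacuum boundary. In that case all smooth data near any affine motion with this profile, however large the motion, give global smooth solutions. The density, pressure, velocity and vacuum boundary approach those of a spherically symmetric self-similar solution, with relative errors smaller than any power of $1/\log t$. For generic data the velocity has no algebraic rate. The Barenblatt solution is the marginal case and is unstable: after a non-radial entropy perturbation of size $\delta$, no smooth solution stays close to it up to time $\exp(C/\delta)$.
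\end{abstract}
\maketitle

\section{Introduction}

A finite mass of ideal gas which flows adiabatically through a porous medium, and is surrounded by vacuum, is governed by the free boundary problem
\begin{subequations}\label{euler}\begin{align}
&\partial_t\rho+\dv(\rho u)=0&&\text{in }\Omega(t),\\
&\rho(\partial_tu+u\cdot\nabla u)+\nabla p=-\rho u&&\text{in }\Omega(t),\label{mom}\\
&\partial_tS+u\cdot\nabla S=0,\qquad p=e^S\rho^\gamma,\qquad\rho>0&&\text{in }\Omega(t),\\
&\rho=p=0,\qquad \mathsf V=u\cdot\mathbf n&&\text{on }\partial\Omega(t).
\end{align}\end{subequations}
Here $\rho,u,p,S$ are the density, velocity, pressure and entropy, $\gamma>1$, and $\Omega(t)\subset\R^n$ with $n\ge2$. The boundary has outer normal $\mathbf n$ and normal velocity $\mathsf V$. It is a \emph{physical vacuum boundary} if the sound speed $c=\sqrt{\gamma p/\rho}$ satisfies
\begin{equation}\label{pv}
-\infty<\nabla_{\mathbf n}(c^2)<0\quad\text{on }\partial\Omega(t).
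\end{equation}

For large times, \eqref{mom} is expected to reduce to Darcy's law $\rho u=-\nabla p$. The reduced system has many self-similar solutions. Let $B$ be the unit ball, and put
\[
\sigma(y)=1-|y|^2,\qquad k=\frac1{n(\gamma-1)+2},\qquad\lambda(t)=\Big(\frac{1+t}k\Big)^k .
\]
A \emph{profile} is a pair
\begin{equation}\label{profile}
\bar\rho=\sigma^ae^{\bar f},\qquad\bar p=\sigma^{a+1}e^{\bar g}\qquad\text{with}\qquad\nabla\bar p=-\bar\rho\,y,
\end{equation}
where $a>0$ and $\bar f,\bar g\in C^\infty(\bar B)$ are radial. Each profile and each $R>0$ give the Darcy flow
\begin{equation}\label{ss}
\rho=(R\lambda)^{-n}\bar\rho\Big(\frac x{R\lambda}\Big),\qquad p=R^{2-n}\lambda^{-n\gamma}\bar p\Big(\frac x{R\lambda}\Big),\qquad u=\frac{kx}{1+t},
\end{equation}
which satisfies \eqref{pv}. The entropy is constant exactly when $a=1/(\gamma-1)$ and $\bar f,\bar g$ are constant. In that case \eqref{ss} is the Barenblatt solution \cite{Ba}.

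T.-P. Liu \cite{Liu} constructed particular isentropic solutions of \eqref{euler} which approach the Barenblatt solution. This raised the question whether smooth flows with a physical vacuum exist for all time and obey Darcy's law asymptotically. For small isentropic perturbations the answer is yes. It is due to Luo and Zeng \cite{LZ} in one dimension and to Zeng \cite{Z17} in spherical symmetry. Without symmetry, Zeng first proved almost global existence for $n=3$ \cite{Z21}, and then global existence for $n=2,3$ \cite{Z25}. All these theorems assume constant entropy. The large-time theory of \eqref{euler} with variable entropy has been developed away from vacuum \cite{HS,Pan,WTH,DY}, and we know of no long-time result with a vacuum boundary in several dimensions.

The purpose of this paper is to treat Liu's question for the full system. The answer differs from the isentropic one, for the following reason. In self-similar variables the expansion acts as a gravitational field $-y$. A gas of variable entropy therefore feels buoyancy, which does not weaken as $t\to\infty$. The relevant quantity is
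\[
\nu=\frac{d\log\bar\rho}{d\log\bar p}\in C^\infty(\bar B),\qquad\text{for which}\qquad\nabla\bar S=(\gamma\nu-1)\frac{\bar\rho}{\bar p}\,y,\qquad\nu|_{\partial B}=\frac a{a+1}.
\]
The strict \emph{Schwarzschild criterion} for the absence of convection is
\begin{equation}\label{S}
\nu>1/\gamma\quad\text{on }\bar B.
\end{equation}
We prove that \eqref{S} is necessary and sufficient for the nonlinear stability of \eqref{ss}. For example, the polytrope $\bar\rho=\sigma^a$, $\bar p=\sigma^{a+1}/(2a+2)$ is stable exactly when $a>1/(\gamma-1)$. The Barenblatt profile is the excluded endpoint.

The isentropic theory rests on the fact that the curl of the pressure force vanishes. Here it does not, and at the vacuum boundary it is a term of top order. Moreover, the linearized operator has an infinite-dimensional kernel and no spectral gap, and the limiting profile is not known in advance. We avoid curl estimates altogether. The linearized energy is controlled by two divergence operators, and both of them shift the degree of orthogonal polynomials on the ball. So a single operator commutes with both and measures all space derivatives. An explicit computation of the spectrum then gives decay in $\log t$ at the price of derivatives. We recover these derivatives by the Nash--Moser theorem on the whole time axis, taking the limiting profile and the final labels of the particles as additional unknowns.

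We close with related work and the sources of our tools. Local well-posedness in a physical vacuum was proved for isentropic gases in \cite{CS,JM}. Without damping, the affine motions of Sideris \cite{Si} expand linearly, and their stability was proved in \cite{HJ,ShS}. Rickard, Had\v zi\'c and Jang \cite{RHJ} extended this to variable bounded entropy; there the fast expansion suppresses buoyancy and no sign condition is needed. The relation between \eqref{S} and the second variation of the energy is classical \cite{Le}. The closest analogue of our results concerns stratified states of the incompressible porous media equation in fixed domains \cite{El,CCL,Park,BMN}, where decay is also paid for with derivatives. Our instability proof follows the idea of Kiselev and Yao \cite{KY} of exploiting a monotone energy. The Nash--Moser method was applied locally in time to free boundary flows by Lindblad \cite{Li} and Makino \cite{Ma}. Polynomial eigenfunctions are familiar from the linearized porous medium equation \cite{Se}.

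\section{Reformulation of the problem and main results}

\subsection{Lagrangian variables and ansatz}
As in \cite{LZ,Z17,Z21}, we correct $\lambda$ so as to obtain exact solutions. Let
\[
\theta_{tt}+\theta_t=\theta^{1-1/k},\qquad(\theta,\theta_t)(0)=(\lambda,\lambda_t)(0),
\]
and put
\[
\ve=\theta^{-1/k},\qquad w=\theta_t/\theta,\qquad\mu=1-(k^{-1}-2)w,\qquad\tau=\int_0^t\ve\,dt .
\]
Primes on functions of time denote $\tau$-derivatives. We have $w_t=\ve-w-w^2$, $\ve_t=-w\ve/k$ and $w(0)=\ve(0)=k$, so $0<w,\ve\le k$. The ratio $q=w/\ve$ solves $q_t=1-q+(k^{-1}-1)wq$, hence $1\le q\le1/k$. Since $(1/\ve)_t=q/k$, we get $\ve\sim(1+t)^{-1}$, and then $q=1+O(\ve)$. Therefore
\begin{gather}
0<\ve\le ke^{-\tau/k},\qquad\ve'<0,\qquad2k\le\mu\le1,\qquad|\ve'|+|\mu'|\les\ve,\label{coef}\\
\tau=k\log(1+t)+O(1),\qquad\theta/\lambda,\ \theta_t/\lambda_t=1+O(t^{-1}\log t).\label{asym}
\end{gather}

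Write the flow map as $x=\theta(t)\eta(\tau,y)$, $y\in B$, and let $J=\det\nabla\eta$. Conservation of mass and entropy give
\[
\rho(t,x)=\theta^{-n}\rho_0J^{-1},\qquad p(t,x)=\theta^{-n\gamma}p_0J^{-\gamma},
\]
where $\rho_0,p_0$ depend only on $y$. We take
\[
\rho_0=\sigma^ae^f,\qquad p_0=\sigma^{a+1}e^g,\qquad f,g\in C^\infty(\bar B)\ \text{not necessarily radial}.
\]
Then \eqref{pv} holds, and \eqref{euler} becomes
\begin{equation}\label{eq}
\cF(\eta):=\ve\eta''+\mu\eta'+\cN(\eta)=0,\qquad(\eta,\eta')(0)=(\eta_0,\eta_1),
\end{equation}
where
\[
\cN(\eta)=\eta+\rho_0^{-1}\dv\big(p_0J^{1-\gamma}(\nabla\eta)^{-T}\big).
\]
The coefficients of $\cN$ are smooth on $\bar B$. A \emph{smooth solution} is a $C^2$ path in $C^\infty(\bar B;\R^n)$ which solves \eqref{eq} and consists of orientation-preserving embeddings of $\bar B$. The \emph{data} are $(\eta_0,\eta_1,f,g)$.

Define $\hat\rho,\hat p$ on $\eta(B)$ by $\hat\rho\circ\eta=\rho_0J^{-1}$ and $\hat p\circ\eta=p_0J^{-\gamma}$. Then $\cN(\eta)=(x+\nabla\hat p/\hat\rho)\circ\eta$. Also, $\cN$ is the gradient in $L^2(\rho_0dy)$ of
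\[
V(\eta)=\int_B\Big(\frac12\rho_0|\eta|^2+\frac{p_0J^{1-\gamma}}{\gamma-1}\Big)dy .
\]
So by \eqref{coef} smooth solutions satisfy
\begin{equation}\label{energy}
\frac d{d\tau}\Big(\frac\ve2\int\rho_0|\eta'|^2+V(\eta)\Big)\le-2k\int\rho_0|\eta'|^2 .
\end{equation}
For $R>0$ and an orientation-preserving diffeomorphism $\varphi$ of $\bar B$, the substitution
\begin{equation}\label{action}
(\eta,\rho_0,p_0)\mapsto\big(R\,\eta\circ\varphi,\ (\rho_0\circ\varphi)\det\nabla\varphi,\ R^{1/k}(p_0\circ\varphi)(\det\nabla\varphi)^\gamma\big)
\end{equation}
changes $\cF(\eta)$ into $R\,\cF(\eta)\circ\varphi$.

If $(\rho_0,p_0)$ is a profile, then $\eta=\id$ is a solution. More generally, so is the \emph{affine motion} $\eta=A(\tau)y$, where
\begin{equation}\label{affine}
\ve A''+\mu A'+A-(\det A)^{1-\gamma}A^{-T}=0,\qquad(A,A')(0)=(A_0,A_1).
\end{equation}

\subsection{Main results}

\begin{thm}\label{main}
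Let $n\ge2$ and $\gamma>1$, and let $(\bar\rho,\bar p)$ be a profile satisfying \eqref{S}. Let $A_0,A_1$ be any $n\times n$ matrices with $\det A_0>0$. There are $s_0,\delta_0,C>0$ such that, for all smooth data with
\[
\delta:=\|(\eta_0-A_0y,\ \eta_1-A_1y,\ f-\bar f,\ g-\bar g)\|_{C^{s_0}(\bar B)}<\delta_0,
\]
problem \eqref{eq} has a unique global smooth solution, and $\sup_\tau\|\eta-A(\tau)y\|_{C^2}\le C\delta$.

Moreover, there are a profile $(\rho_\infty,p_\infty)$ satisfying \eqref{S}, a number $R>0$ and a diffeomorphism $\varphi$ such that $(\eta,\rho_0,p_0)$ is the image of $(\id+\zeta,\rho_\infty,p_\infty)$ under \eqref{action}, where
\begin{equation}\label{rate}
\|\zeta(\tau)\|_{C^s}+\|\zeta'(\tau)\|_{C^s}=O(\tau^{-N})\quad\text{for all }s,N .
\end{equation}
\end{thm}

\begin{rmk}
Let $o$ denote quantities which are $O((\log t)^{-N})$ in $C^s(\bar B)$ for all $s,N$. By \eqref{asym} and \eqref{rate}, $\Omega(t)$ is the image of $B$ under a map $x(t,y)=R\lambda(t)(y+o)$, and at $x=x(t,y)$,
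\[
\rho=(R\lambda)^{-n}\rho_\infty(y)(1+o),\qquad p=R^{2-n}\lambda^{-n\gamma}p_\infty(y)(1+o),\qquad u=R\lambda_t\,(y+o).
\]
Thus the vacuum boundary becomes spherical, and the flow approaches \eqref{ss} in relative error up to the boundary. The initial shape may be close to any ellipsoid, and the initial vorticity may be large.
\end{rmk}

The solutions of Theorem \ref{main} have bounded distortion, in the sense that
\begin{equation}\label{bdd}
\sup_{\tau\ge0}\Big(\|\eta(\tau)\|_{C^2}+\sup_{y\ne z}\frac{|y-z|}{|\eta(\tau,y)-\eta(\tau,z)|}\Big)<\infty .
\end{equation}
Even this weak form of stability fails without \eqref{S}.

\begin{thm}\label{unstable}
If a profile does not satisfy \eqref{S}, then every $C^\infty$ neighborhood of $(\id,0,\bar f,\bar g)$ contains data for which no global smooth solution satisfies \eqref{bdd}. When $a=1/(\gamma-1)$, this is the case for all data whose entropy $g-\gamma f$ is not constant on $\partial B$.
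\end{thm}

The last theorem shows that the logarithmic time scale is intrinsic. Note that $\theta\ve\eta'=u-wx$, so $\eta'$ is the relative error in the velocity.

\begin{thm}\label{slow}
{\rm(i)} Among the data in Theorem \ref{main}, those for which $\|\eta'\|_{L^2(\rho_0dy)}=O(t^{-\alpha})$ for some $\alpha>0$ form a meagre set in the $C^\infty$ topology.

{\rm(ii)} Let $(\bar\rho,\bar p)$ be a Barenblatt profile, and let $\psi\in C^\infty(\bar B)$ be non-radial. There are $c_0,C>0$ such that, for all small $\delta>0$, no smooth solution with $\eta_0=\id$, $\eta_1=0$, $\rho_0=(1+\delta\psi)\bar\rho$ and $p_0=\bar p$ satisfies $\|\eta-\id\|_{C^1}\le c_0$ for all $0\le t\le\exp(C/\delta)$.
\end{thm}

\begin{rmk}
By part (ii), an almost global bound of the kind proved in \cite{Z21} cannot be made global once the entropy varies, in contrast with \cite{Z25}. Condition \eqref{S} implies $a(\gamma-1)>1$, so that $\bar S$ grows like $\log(1/\sigma)$ at the boundary. By Theorem \ref{unstable} this cannot be avoided. Theorem \ref{main} does not contain the isentropic theorem of \cite{Z25}. Theorems \ref{unstable} and \ref{slow}(ii) make no assertion about existence, and do not decide whether smoothness is lost in finite time.
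\end{rmk}

\section{Basic inequalities}

\subsection{Weighted spaces and tame maps}
For $b\in\{a-1,a,a+1\}$ let $L^2_b=L^2(B,\sigma^bdy)$. Let $\cV^b_m$ be the space of polynomials of degree at most $m$ which are orthogonal in $L_b^2$ to all polynomials of lower degree, and let $\pi_m$ be the orthogonal projection onto it. Define
\[
\Lambda=m+2+b-a\ \text{ on }\cV_m^b,\qquad\|u\|_s=\|\Lambda^su\|_{L^2_b}.
\]
Unless otherwise stated, $b=a$. A function on $\bar B$ may be regarded as a function on $\mathbb S^n=\{(y,z):|y|^2+z^2=1\}$ which is even in $z$. Let $|u|_s$ be its $C^s(\mathbb S^n)$ norm.

\begin{lem}\label{grad}
There is $r_0$ such that $\|u\|_s\les|u|_{s+1}$ and $|u|_s\les\|u\|_{s+r_0}$ for all integers $s\geq 0$. These norms define the topology of $C^\infty(\bar B)$. The map $u\mapsto\partial_iu$, and the map $u\mapsto r^{-1}\partial_ru$ on radial functions, where $r=|y|$, lose at most $r_0$ orders in them.
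\end{lem}

\begin{proof}
Apply Jackson's theorem on the sphere \cite{DX}, symmetrize in $z$, and use $z^2=\sigma$. This gives a polynomial $q(y)$ of degree at most $m$ with
\begin{equation}\label{jackson}
\|u-q\|_{L^\infty}\les(1+m)^{-s}|u|_s ,
\end{equation}
and the first inequality follows. For polynomials of degree at most $m$, the inequalities of Bernstein and Markov give $|q|_s\les(1+m)^s\|q\|_{L^\infty}$ and $\|\nabla q\|_{L^\infty}\le m^2\|q\|_{L^\infty}$. The latter implies $\|q\|_{L^\infty}\les(1+m)^C\|q\|_{L^2_b}$. Also $r^{-1}\partial_ru=\int_0^1\xi^{n-1}(\Delta u)(\xi y)\,d\xi$ for radial $u$. Now apply these facts to each $\pi_mu$ and sum.
\end{proof}

We use the terminology of Hamilton \cite{Ha}. A continuous map $P$ between graded Fr\'echet spaces is \emph{tame} if locally $\|P(u)\|_s\le C_s(1+\|u\|_{s+r_0})$ for some $r_0$ and all $s$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. For a family of linear maps $T(u)$, the tame estimate reads
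\[
\|T(u)F\|_s\le C_s\big(\|F\|_{s+r_0}+\|u\|_{s+r_0}\|F\|_{r_0}\big).
\]
Compositions of such maps are of the same kind.

Grouping the $\pi_m$ into dyadic blocks shows that $C^\infty(\bar B)$ is a tame space, that is, a tame direct summand of a space of exponentially decreasing sequences in a Banach space. By Lemma \ref{grad} and \cite[II.2]{Ha} applied on $\mathbb S^n$, the following operations are smooth tame: nonlinear differential operators with smooth coefficients; composition with diffeomorphisms of $\mathbb S^n$ and their inverses; and division by $\sigma=z^2$ of functions vanishing on $\partial B$. We shall use two theorems.

\begin{itemize}
\item[(H1)] \cite[Theorem II.3.1.1]{Ha} If a smooth tame family of linear bijections has a tame family of inverses, then the family of inverses is smooth tame.
\item[(H2)] \cite[Theorem III.1.1.3]{Ha} Let $\cP$ be a smooth tame map from an open subset of a tame space to a tame space. If $d\cP$ has a smooth tame family of right inverses, then for each $u_0$ the map $\cP$ has a smooth tame right inverse near $\cP(u_0)$, which sends $\cP(u_0)$ to $u_0$.
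\end{itemize}
In (H1) only the tame estimate has to be checked. Continuity then follows from the identity $T(u)^{-1}-T(v)^{-1}=T(u)^{-1}(T(v)-T(u))T(v)^{-1}$.

\subsection{Commutators}
For $\phi\in C^\infty(\bar B)$ define $T_\phi:L^2_b\to L^2_{\tilde b}$ by
\[
\langle T_\phi u,v\rangle=\int\sigma^{\max(b,\tilde b)}\phi\,uv\,dy,\qquad\text{that is,}\qquad T_\phi u=\sigma^{(b-\tilde b)_+}\phi u .
\]
Its norm is at most $\|\phi\|_{L^\infty}$. A matrix of such operators will be called a \emph{multiplier}, and the functions $\phi$ its coefficients.

\begin{lem}\label{comm}
For integers $s\ge1$ and $i=0,1$,
\[
\|T_\phi u\|_s\les|\phi|_3\|u\|_s+|\phi|_{s+3}\|u\|_0,\qquad
\|[\Lambda^s,T_\phi]u\|_i\les|\phi|_3\|u\|_{s-1+i}+|\phi|_{s+3}\|u\|_0 .
\]
\end{lem}

\begin{proof}
If $q$ is a polynomial, then $T_q$ and its adjoint raise degrees by at most $\deg q+4$. So $\pi_{\tilde m}T_q\pi_m=0$ when $|m-\tilde m|>\deg q+4$. With $d=1+|m-\tilde m|$, \eqref{jackson} gives $\|\pi_{\tilde m}T_\phi\pi_m\|\les d^{-j}|\phi|_j$ for every $j$. The corresponding eigenvalues $\alpha,\tilde\alpha\ge1$ of $\Lambda$ satisfy
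\[
\tilde\alpha^s\les\alpha^s+d^s,\qquad\tilde\alpha^i|\tilde\alpha^s-\alpha^s|\les d\,\alpha^{s-1+i}+d^{s+i}.
\]
Take $j=3$ for the first terms on the right and $j=s+3$ for the second, and apply Young's inequality for sequences.
\end{proof}

\subsection{Two divergence operators}
For a vector field $Y$ put
\[
\dv_\sigma Y=\sigma^{1-a}\dv(\sigma^aY)=\sigma\dv Y-2a\,y\cdot Y,
\]
and
\[
DY=(\dv Y,\dv_\sigma Y)\in L^2_{a+1}\oplus L^2_{a-1},\qquad\bD Y=(DY,Y).
\]
Since $a>0$, integration by parts gives
\[
D^*(q_1,q_2)=-\sigma\nabla q_1+2(a+1)q_1y-\nabla q_2 .
\]
Counting degrees in $D$ and $D^*$, we see that $D$ maps $(\cV^a_m)^n$ into $\cV^{a+1}_{m-1}\oplus\cV^{a-1}_{m+1}$, and that $D^*$ maps the latter space into the former. Hence
\begin{equation}\label{intertwine}
\Lambda\bD=\bD\Lambda .
\end{equation}
The kernel of $D$ on smooth fields is
\[
\cK=\{X\in C^\infty(\bar B;\R^n):\dv X=0,\ y\cdot X=0\}.
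\]
Let $\Pi$ be the orthogonal projection onto its closure in $L^2_a$. It commutes with $\Lambda$. It also commutes with multiplication by smooth radial functions, since these preserve $\cK$.

\begin{lem}\label{gap}
For all real $s$,
\[
\|DY\|_{s-1}\les\|Y\|_s,\qquad\|(1-\Pi)Y\|_{s-1}\les\|DY\|_s .
\]
Moreover, $D^*D$ has arbitrarily small positive eigenvalues with polynomial eigenvectors.
\end{lem}

\begin{proof}
For the inequalities it suffices to show that the nonzero eigenvalues of $DD^*$ on $\cV^{a+1}_{m-1}\oplus\cV^{a-1}_{m+1}$ lie between $c(1+m)^{-2}$ and $C(1+m)^2$. Taking the part of top degree identifies $\cV_m^b$ with the homogeneous polynomials of degree $m$. So we may compute with these, replacing $\sigma$ by $-r^2$.

Let $h$ be a homogeneous harmonic polynomial of degree $l$, where $m+1=l+2j$. Put
\[
q_1=r^{2j-2}h,\qquad q_2=r^{2j}h,\qquad e_1=r^{2j}\nabla h,\qquad e_2=r^{2j-2}h\,y .
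\]
For $j\ge1$,
\begin{align*}
D^*(q_1,0)&=e_1+2(j+a)e_2,& De_1&=\big(2jl\,q_1,\ -2l(j+a)q_2\big),\\
D^*(0,q_2)&=-e_1-2je_2,& De_2&=\big((n+m-1)q_1,\ -(n+m-1+2a)q_2\big).
\end{align*}
Thus $DD^*$ preserves the plane spanned by $(q_1,0)$ and $(0,q_2)$. On this plane
\[
\det=4a^2l(l+n-2),\qquad\operatorname{tr}=2jl+2(j+a)(l+n+m-1)+2j(n+m-1+2a)\sim j(m+1).
\]
For $j=0$ only $(0,q_2)$ occurs, and it is an eigenvector with eigenvalue $2a(m+1)$. These subspaces span the whole space, and all eigenvalues are nonnegative.

If $l=0$, the nonzero eigenvalue is the trace. If $l\ge1$, both eigenvalues lie between $\det/\operatorname{tr}$ and $\operatorname{tr}$. This proves the bounds. For $l=1$ and large even $m$, the smaller eigenvalue is positive and $O(m^{-2})$.
\end{proof}

\subsection{Two ordinary differential equations}
By \eqref{coef}, $\mu/\ve\ge1+k/\ve$. Hence a solution of $\ve v'+\mu v=h$ in a Banach space satisfies
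\begin{equation}\label{relax}
\|v(\tau)\|\le e^{-(\tau-\tau_0)}\|v(\tau_0)\|+k^{-1}\sup_{\tau_0\le\tau_1\le\tau}e^{-(\tau-\tau_1)}\|h(\tau_1)\| .
\end{equation}

\begin{lem}\label{aff}
The solution of \eqref{affine} is global. There is $O\in SO(n)$ such that $A-O$, $A'$ and $\ve A''$ decay exponentially in $\tau$.
\end{lem}

\begin{proof}
The equation is $\ve A''+\mu A'+\nabla U(A)=0$, where $U=\frac12|A|^2+(\det A)^{1-\gamma}/(\gamma-1)$. Since $\frac\ve2|A'|^2+U$ decreases, $A$ is global and stays in a compact subset of $\{\det A>0\}$. The critical set of $U$ is $SO(n)$, and the Hessian at $I$ is $\frac12|M+M^T|^2+(\gamma-1)(\operatorname{tr}M)^2$. So on that compact set
\[
|\nabla U|^2\sim U-U(I)\sim\operatorname{dist}(A,SO(n))^2 .
\]
For small $c>0$, the function $H=\frac\ve2|A'|^2+U-U(I)+c\ve\nabla U\cdot A'$ is comparable to $\ve|A'|^2+|\nabla U|^2$. It satisfies $-H'\gtrsim|A'|^2+|\nabla U|^2\gtrsim H$. Thus $\nabla U(A)$ decays exponentially, and \eqref{relax} gives the rest.
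\end{proof}

\section{Energy estimates}\label{sec4}

In this section and the next, $(\rho_0,p_0)$ is a profile satisfying \eqref{S}. It is determined by the radial function $g$, through
\begin{equation}\label{fg}
e^f=e^g\big(2(a+1)-\sigma r^{-1}\partial_rg\big),
\end{equation}
and the admissible $g$ form an open set of radial functions. We write
\[
L_\eta=d\cN(\eta),\qquad L=L_{\id},\qquad\cL_\eta=\ve\partial_\tau^2+\mu\partial_\tau+L_\eta .
\]

\subsection{The linearized operator}
The operator $L_\eta$ is symmetric in $L^2(\rho_0dy)$, and $Q_\eta(\omega)=\int\rho_0L_\eta\omega\cdot\omega$ is the second variation of $V$. We use the unknown $Y$ defined by
\begin{equation}\label{good}
\omega=e^{-f/2}(\nabla\eta)Y .
\end{equation}

\begin{lem}\label{form}
Let $\eta$ be an embedding. There are self-adjoint multipliers $\cA_\eta$ and $\cA^0$, whose coefficients are smooth tame functions of $(\eta,g)$ and of $g$ respectively, such that
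\begin{align}
Q_\eta(\omega)&=\langle\cA_\eta\bD Y,\bD Y\rangle\ge c\|DY\|_0^2-C\|Y\|_0^2,\label{garding}\\
Q_{\id}(\omega)&=\langle\cA^0DY,DY\rangle\sim\|DY\|_0^2 .\label{coercive}
\end{align}
\end{lem}

\begin{proof}
Regard $\omega$ as a vector field on $\eta(B)$. Differentiating $V$ twice gives
\[
Q_\eta=\int_{\eta(B)}\hat\rho|\omega|^2+(\gamma-1)\hat p(\dv\omega)^2+\hat p\,\partial_i\omega_j\partial_j\omega_i .
\]
Insert $\partial_i\omega_j\partial_j\omega_i=(\dv\omega)^2+\partial_i\partial_j(\omega_i\omega_j)-2\dv(\omega\dv\omega)$ and integrate by parts. There are no boundary terms, because $a>0$. Thus
\begin{equation}\label{Q1}
Q_\eta=\int_{\eta(B)}\gamma\hat p(\dv\omega)^2+2(\omega\cdot\nabla\hat p)\dv\omega+(\nabla^2\hat p+\hat\rho I)(\omega,\omega).
\end{equation}
Write $\hat p=H^{a+1}$ and $\gamma_0=1+1/a$. By \eqref{S} on $\partial B$, we have $\gamma>\gamma_0$. The integrand in \eqref{Q1} equals
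\[
(\gamma-\gamma_0)H^{a+1}(\dv\omega)^2+\gamma_0H^{a-1}(H\dv\omega+a\,\omega\cdot\nabla H)^2+\big((a+1)H^a\nabla^2H+\hat\rho I\big)(\omega,\omega).
\]
Here $H\circ\eta=\sigma h$, with $h=(e^gJ^{-\gamma})^{1/(a+1)}$ smooth and positive. Put $b_1=\nabla\log(Je^{-f/2})$ and $b_2=b_1+a\nabla\log h$. By \eqref{good},
\[
(\dv\omega)\circ\eta=e^{-f/2}(\dv Y+b_1\cdot Y),\qquad
(H\dv\omega+a\,\omega\cdot\nabla H)\circ\eta=he^{-f/2}(\dv_\sigma Y+\sigma b_2\cdot Y).
\]
Hence
\begin{equation}\label{Q2}
Q_\eta=\int_B\sigma^{a+1}c_1(\dv Y+b_1\cdot Y)^2+\sigma^{a-1}c_2(\dv_\sigma Y+\sigma b_2\cdot Y)^2+\sigma^ac_3(Y,Y),
\end{equation}
with smooth functions $c_1,c_2>0$ and a smooth symmetric matrix $c_3$. This proves \eqref{garding}.

Now let $\eta=\id$. Then $\nabla H=-\phi y$, where $\phi=\rho_0/((a+1)H^a)$ is smooth and radial. So $(a+1)H^a\nabla^2H+\rho_0I=-(a+1)H^a\nabla\phi\otimes y$. Thus $b_1,b_2$ are smooth multiples of $y$, and $c_3$ is a smooth multiple of $y\otimes y$. Substitute $2a\,y\cdot Y=\sigma\dv Y-\dv_\sigma Y$ in \eqref{Q2}. Every term containing $\dv Y$ then carries the weight $\sigma^{a+1}$, so the result has the form $\langle\cA^0DY,DY\rangle$.

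Finally, $\nabla^2p_0+\rho_0I=\nu\rho_0^2p_0^{-1}y\otimes y$, so \eqref{Q1} gives
\begin{equation}\label{Q3}
Q_{\id}=\int_B\gamma p_0\Big(\dv\omega-\frac{\rho_0\,y\cdot\omega}{\gamma p_0}\Big)^2+\Big(\nu-\frac1\gamma\Big)\frac{\rho_0^2}{p_0}(y\cdot\omega)^2 .
\end{equation}
By \eqref{S} this is comparable to $\int\sigma^{a+1}(\dv\omega)^2+\sigma^{a-1}(y\cdot\omega)^2$. Since $f$ is radial, it is also comparable to $\|DY\|_0^2$.
\end{proof}

In particular,
\begin{equation}\label{L}
L=e^{-f/2}D^*\cA^0De^{f/2},\qquad L\Pi=\Pi L=0 .
\end{equation}
Formula \eqref{Q3} holds for every profile, whether or not it satisfies \eqref{S}.

\subsection{Estimates of all orders}
Let $\cY_N$ be the space of continuous paths $F:[0,\infty)\to C^\infty(\bar B;\R^n)$ for which all the norms $\sup_\tau(1+\tau)^N\|F(\tau)\|_s$ are finite. For $N\ge2$ let
\[
\cX_N=\{\zeta\in\cY_{N-1}:\ \zeta',\ \ve\zeta'',\ (1-\Pi)\zeta\in\cY_N\},
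\]
graded by the sums of the corresponding norms. Dyadic blocks show again that these are tame spaces.

Let $\mathcal U$ be the open set of pairs $(\zeta,g)$ such that $g$ is admissible, $\zeta\in\cX_3$, and $\eta=\id+\zeta$ is an embedding for each $\tau$. By \eqref{L} and Taylor's formula, $\cN(\eta)$ is the sum of $L(1-\Pi)\zeta$ and a term quadratic in $\zeta$. Hence
\begin{equation}\label{Ftame}
(\zeta,g)\mapsto\cF(\id+\zeta)\quad\text{is a smooth tame map from }\mathcal U\text{ to }\cY_3 .
\end{equation}
Put
\[
M_s=1+\|\zeta\|_{\cX_3,s+r_0}+\|g\|_{s+r_0},\qquad\beta=(1+\tau)^{-2},
\]
with $r_0$ fixed and large. Constants below may depend on $s$. They are uniform in a neighborhood of each point of $\mathcal U$, on which we may assume that finitely many of the $M_s$ are bounded. No smallness of $\zeta$ is required.

For a solution of $\cL_\eta\omega=F$, with $Y$ as in \eqref{good}, define
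\[
E_s=\ve^2\|Y'\|_s^2+\ve\|DY\|_s^2+\|Y\|_s^2,\qquad\fD_s=\ve\|Y'\|_s^2+\|DY\|_s^2,\qquad\tilde F=e^{f/2}(\nabla\eta)^TF .
\]

\begin{prop}\label{en}
Let $(\zeta,g)\in\mathcal U$, $\tau_0\ge0$ and $F\in\cY_0$. For any smooth data at $\tau_0$, the equation $\cL_\eta\omega=F$ has a unique solution $\omega\in C^2([0,\infty);C^\infty)$. For $\tau\ge\tau_0$ and integers $s\ge0$,
\begin{equation}\label{est}
E_s(\tau)+\int_{\tau_0}^\tau\fD_s\les K_s^2+M_s^2K_1^2,\qquad K_s=E_s(\tau_0)^{1/2}+\int_{\tau_0}^\tau\|\tilde F\|_s .
\end{equation}
For $s=0$ the term with $K_1$ is absent. The constants do not depend on $\tau_0$ or $\tau$.
\end{prop}

\begin{proof}
\emph{Step 1: the equation for $Y$.} Let $P=\nabla\eta$, $G=P^TP$ and $\Theta=\ve Y''+\mu Y'$. Let $\cA=\cA^0+\cA^1$, where $\cA^1=\cA_\eta-\cA_{\id}$ and $\cA^0$ is extended by zero to the last component of $\bD Y$. By Lemma \ref{form}, $\cA$ represents the same form as $\cA_\eta$, and the equation becomes
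\begin{equation}\label{Yeq}
G\Theta+\bD^*\cA\bD Y=\hat F:=\tilde F-2\ve P^TP'Y'-P^T(\ve P''+\mu P')Y .
\end{equation}
In the norm $|\cdot|_{s+3}$, the coefficients of $G^{\pm1}$ and $\cA^0$ are $O(M_s)$. Those of $G-I$, $G'$, $\cA^1$, $(\cA^1)'$, $P^TP'$ and $P^T(\ve P''+\mu P')$ are $O(\beta M_s)$. Put
\[
I_s=E_s+\fD_s,\qquad\Phi_s=\|\tilde F\|_s+M_s\|\tilde F\|_0 .
\]
Lemma \ref{comm} gives
\begin{equation}\label{Fhat}
\|\hat F\|_s\les\|\tilde F\|_s+\beta\big(E_s^{1/2}+M_sE_0^{1/2}\big).
\end{equation}
Solving \eqref{Yeq} for $\Theta$ and using Lemma \ref{gap}, we get for $s\ge1$
\begin{equation}\label{Theta}
\|\Theta\|_{s-1}+M_s\|\Theta\|_0\les\Phi_s+I_s^{1/2}+M_sI_1^{1/2}.
\end{equation}

\emph{Step 2: the principal terms.} By \eqref{intertwine}, $Z=\Lambda^sY$ solves
\begin{equation}\label{Zeq}
G(\ve Z''+\mu Z')+\bD^*\cA\bD Z=\Lambda^s\hat F-[\Lambda^s,G]\Theta-\bD^*[\Lambda^s,\cA]\bD Y .
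\end{equation}
We take the inner product with $\ve Z'+kZ$. Define
\[
\fE_s=\frac{\ve^2}2\langle GZ',Z'\rangle+k\ve\langle GZ',Z\rangle+\frac{k\mu}2\langle GZ,Z\rangle+\frac\ve2\langle\cA\bD Z,\bD Z\rangle+C_0\ve\|Z\|_0^2 .
\]
Since $\mu\ge2k$, \eqref{garding} gives $\fE_s\sim E_s$ if $C_0$ is large. The left side of \eqref{Zeq} contributes
\[
\fE_s'+(\mu-k)\ve\langle GZ',Z'\rangle+k\langle\cA^0DZ,DZ\rangle+O(\beta I_s).
\]
Indeed, the remaining terms are $k\langle\cA^1\bD Z,\bD Z\rangle$, the derivative of $C_0\ve\|Z\|_0^2$, and terms in which $\partial_\tau$ falls on $\ve$, $\mu$, $G$ or $\cA$. Each of them is $O((\beta+\sqrt\ve)I_s)$, and $\sqrt\ve\les\beta$ by \eqref{coef}. By \eqref{coercive}, the two dissipative terms are bounded below by $c\fD_s$.

\emph{Step 3: the commutators.} They vanish for $s=0$. Let $s\ge1$. Since $[\Lambda^s,G]=[\Lambda^s,G-I]$, Lemma \ref{comm} and \eqref{Theta} give
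\[
|\langle[\Lambda^s,G]\Theta,\ve Z'+kZ\rangle|\les\beta\big(\Phi_s+I_s^{1/2}+M_sI_1^{1/2}\big)E_s^{1/2}.
\]
Next, $\|\bD Z'\|_{-1}\les\|Z'\|_0$ by Lemma \ref{gap}. So Lemma \ref{comm} with $i=1$ gives
\[
\ve|\langle[\Lambda^s,\cA]\bD Y,\bD Z'\rangle|\les\sqrt\ve\,\big(I_s^{1/2}+M_sI_0^{1/2}\big)\fD_s^{1/2}.
\]
With $i=0$ it gives
\begin{align*}
|\langle[\Lambda^s,\cA^1]\bD Y,\bD Z\rangle|&\les\beta\big(I_s^{1/2}+M_sI_0^{1/2}\big)I_s^{1/2},\\
|\langle[\Lambda^s,\cA^0]DY,DZ\rangle|&\les\big(\fD_{s-1}^{1/2}+M_s\fD_0^{1/2}\big)\fD_s^{1/2}.
\end{align*}
Only the last term has no decaying factor, and it involves the dissipation alone. Together with \eqref{Fhat} and Young's inequality, these bounds yield
\begin{equation}\label{diff}
\fE_s'+c\fD_s\le C_s\big(\beta E_s+\beta\fD_s+\Phi_sE_s^{1/2}+\mathcal R_s\big),
\end{equation}
where $\mathcal R_0=0$, $\mathcal R_1=\fD_0$, and $\mathcal R_s=\fD_{s-1}+M_s^2(\fD_1+\beta E_1)$ for $s\ge2$.

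For $\tau$ larger than some $\tau_s$, the term $C_s\beta\fD_s$ is absorbed by the left side. For $\tau\le\tau_s$ we have $\fD_s\le E_s/\ve\les\beta E_s$. Since $\beta$ is integrable, Gronwall's inequality and induction on $s$ give \eqref{est}. The case $s=0$ gives uniqueness.

\emph{Step 4: existence.} Replace $\bD$ in \eqref{Yeq} by $\bD\sum_{m\le j}\pi_m$. This gives a linear ordinary differential equation with bounded coefficients in each norm $\|\cdot\|_s$. The truncated operator still commutes with $\Lambda$ and has order one, uniformly in $j$. On a bounded time interval $\fD_s\les E_s$. So the computation above, with the truncated operator in $E_s$, bounds $|\fE_s'|$ by a multiple of $1+\fE_s$, uniformly in $j$. This works in both directions of time. The Arzel\`a--Ascoli theorem gives a solution as $j\to\infty$.
\end{proof}

\section{Decay estimates}

\begin{lem}\label{elliptic}
The operator $L$ is a bijection of $(1-\Pi)C^\infty(\bar B;\R^n)$. Its inverse is a smooth tame family depending on $g$.
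\end{lem}

\begin{proof}
By \eqref{L} it suffices to solve $D^*\cA^0DY=F$ with $\Pi Y=\Pi F=0$. By \eqref{coercive}, the Galerkin problem on polynomials of degree at most $j$ orthogonal to $\cK$ is uniquely solvable. Test it with $\Lambda^{2s}Y$. Lemmas \ref{comm} and \ref{gap} give $\|DY\|_0\les\|F\|_1$ and
\[
\|DY\|_s\les\|F\|_{s+1}+\|DY\|_{s-1}+M_s\|DY\|_0 .
\]
Hence $\|Y\|_{s-1}\les\|F\|_{s+1}+M_s\|F\|_1$, uniformly in $j$. Let $j\to\infty$ and apply (H1). Injectivity follows from \eqref{coercive}.
\end{proof}

\begin{lem}\label{model}
Let $N\ge2$ be an integer and $F\in\cY_N$. Every smooth solution of $\cL_{\id}\omega=F$ has the form $\omega=X+\xi$, with $X\in\cK$ and $\xi\in\cX_N$. The linear map $(F,\omega(0),\omega'(0))\mapsto(X,\xi)$ satisfies tame estimates with parameter $g$.
\end{lem}

\begin{proof}
Let $U(\tau,\tau_0)$ be the propagator of the homogeneous equation, acting on pairs $(Y,\ve Y')$. It commutes with $\Pi$. If $\Pi Y\equiv0$, then $E_s\les\fD_{s+1}$ by Lemma \ref{gap}. Apply \eqref{est} from an intermediate time, and integrate over this time. For $s\ge1$ we obtain
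\[
(\tau-\tau_0)E_s(\tau)\les\int_{\tau_0}^\tau(E_s+M_s^2E_1)\les\int_{\tau_0}^\tau(\fD_{s+1}+M_s^2\fD_2)\les(E_{s+1}+M_{s+1}^2E_2)(\tau_0).
\]
Thus $(1+\tau-\tau_0)^{1/2}U(\tau,\tau_0)(1-\Pi)$ satisfies tame estimates, uniformly in $\tau\ge\tau_0$. Dividing $[\tau_0,\tau]$ into $2N$ equal parts, we get the same for $(1+\tau-\tau_0)^NU(\tau,\tau_0)(1-\Pi)$.

Since $N>1$, Duhamel's formula gives $(1-\Pi)\omega\in\cY_N$. Then
\[
\ve\omega''+\mu\omega'=F-L(1-\Pi)\omega\in\cY_N,
\]
and \eqref{relax} gives $\omega',\ve\omega''\in\cY_N$. So $\omega$ has a limit $X\in\cK$, and $\xi=-\int_\tau^\infty\omega'\in\cY_{N-1}$. Each step satisfies tame estimates.
\end{proof}

The flow of a field $X\in\cK$ preserves $|y|$ and Lebesgue measure. It therefore leaves $(\rho_0,p_0)$ unchanged in \eqref{action}. Differentiating along this flow gives
\begin{equation}\label{cov}
\cL_\eta(X\cdot\nabla\eta)=X\cdot\nabla\cF(\eta).
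\end{equation}

\begin{prop}\label{inverse}
For $(\zeta,g)\in\mathcal U$, the map
\[
(\xi,X)\mapsto(\cL_\eta\omega,\omega(0),\omega'(0)),\qquad\omega=\xi+X\cdot\nabla\eta,
\]
is a bijection from $\cX_3\times\cK$ onto $\cY_3\times C^\infty\times C^\infty$. The inverses form a smooth tame family.
\end{prop}

\begin{proof}
The family itself is smooth tame by \eqref{Ftame} and \eqref{cov}. It is injective by Proposition \ref{en}, because $X=\lim_{\tau\to\infty}\omega$.

Given $F\in\cY_3$ and data, let $\omega$ be the solution from Proposition \ref{en}. Then $\omega\in\cY_0$. The coefficients of $L_\eta-L$ are $O(\beta)$, so
\[
\cL_{\id}\omega=F-(L_\eta-L)\omega\in\cY_2 .
\]
By Lemma \ref{model}, $\omega-X\in\cY_1$ for some $X\in\cK$. Hence $\xi=\omega-X\cdot\nabla\eta\in\cY_1$. By \eqref{cov} and \eqref{Ftame},
\[
\cL_{\id}\xi=F-X\cdot\nabla\cF(\eta)-(L_\eta-L)\xi\in\cY_3 .
\]
Since $\xi\to0$, Lemma \ref{model} now gives $\xi\in\cX_3$. All steps satisfy tame estimates, so (H1) applies.
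\end{proof}

\section{Proof of Theorem \ref{main}}

After a rotation of the labels we may assume that $O=I$ in Lemma \ref{aff}. Then $\bar\zeta=(A(\tau)-I)y$ satisfies $(\bar\zeta,\bar g)\in\mathcal U$.

\emph{Step 1: the nonlinear map.} For a small field $\chi\in C^\infty(\bar B;\R^n)$ put
\[
\varphi=\frac{y+\chi}\ell,\qquad\ell=\big(|y+\chi|^2+\sigma\big)^{1/2}.
\]
Then $\sigma\circ\varphi=\sigma/\ell^2$, so $\varphi$ is a diffeomorphism of $\bar B$. It lifts to the diffeomorphism $(y,z)\mapsto(y+\chi,z)/\ell$ of $\mathbb S^n$.

Given $(\zeta,g)\in\mathcal U$, $R>0$ and $\chi$, apply \eqref{action} to $\id+\zeta$ and to the profile determined by $g$. Let $(\tilde\eta,\sigma^ae^{\tilde f},\sigma^{a+1}e^{\tilde g})$ be the result, and define
\[
\cP(\zeta,g,R,\chi)=\big(R\,\cF(\id+\zeta)\circ\varphi,\ \tilde\eta(0),\ \tilde\eta'(0),\ \tilde f,\ \tilde g\big).
\]
The first component is the left side of \eqref{eq} for the transformed triple. By \eqref{Ftame}, $\cP$ is a smooth tame map into $\cY_3\times C^\infty(\bar B)^{2n+2}$. Also
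\[
\cP(\bar\zeta,\bar g,1,0)=(0,A_0y,A_1y,\bar f,\bar g).
\]

\emph{Step 2: its derivative.} Dots denote variations. We have $\dot\varphi=\ell^{-1}(I-\varphi\otimes\varphi)\dot\chi$. Let $W$ be any smooth field tangent to $\partial B$, and write $y\cdot W=\sigma h$. Then $\dot\chi=\ell\,(W+hy)\circ\varphi$ gives $\dot\varphi=W\circ\varphi$. Put $\dot R=\kappa R$ and $\dot\zeta=\xi$.

Compose the equation $d\cP=\text{(given)}$ with $\varphi^{-1}$, and divide its first three components by $R$. With $\eta=\id+\zeta$, it becomes
\begin{subequations}\begin{gather}
\cL_\eta\xi+\partial_g\cF(\eta)\dot g+\kappa\cF(\eta)+W\cdot\nabla\cF(\eta)=F,\label{la}\\
(\omega,\omega')(0)=(\omega_0,\omega_1),\qquad\text{where }\omega=\xi+\kappa\eta+W\cdot\nabla\eta,\label{lb}\\
\dot f+\rho_0^{-1}\dv(\rho_0W)=f^*,\qquad\dot g+\kappa/k+W\cdot\nabla\log p_0+\gamma\dv W=g^* .\label{lc}
\end{gather}\end{subequations}
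Here $F,\omega_0,\omega_1,f^*,g^*$ are given, and $\partial_g\cF$ includes the dependence of $f$ on $g$. The function $\dot g$ must be radial, and $\dot f$ is tied to it by the linearization of \eqref{fg}, that is,
\begin{equation}\label{lineq}
\nabla(p_0\dot g)=-\rho_0\dot f\,y .
\end{equation}

\emph{Step 3: solution of \eqref{lc}.} The field $F^*=\rho_0^{-1}\nabla(p_0g^*)+f^*y$ is smooth. It is orthogonal to $\cK$ in $L^2(\rho_0dy)$, so $\Pi F^*=0$. Let $v=-L^{-1}F^*$, by Lemma \ref{elliptic}. Linearizing $\cN=(x+\nabla\hat p/\hat\rho)\circ\eta$ at the identity gives
\[
\rho_0Lv=-\nabla(v\cdot\nabla p_0+\gamma p_0\dv v)-\dv(\rho_0v)\,y .
\]
Hence the functions
\[
p_1=p_0g^*-v\cdot\nabla p_0-\gamma p_0\dv v,\qquad\rho_1=\rho_0f^*-\dv(\rho_0v)
\]
satisfy $\nabla p_1=-\rho_1y$. As $n\ge2$, both are radial.

On $\partial B$ we have $p_1/\rho_0=y\cdot v$. So $y\cdot v$ is constant there, and we let $\kappa$ be this constant. Then $W_0=v-\kappa y$ is tangent to $\partial B$. Define smooth functions $\dot f,\dot g$ by \eqref{lc} with $W=W_0$. Since $n\gamma-1/k=n-2$,
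\[
p_0\dot g=p_1+\kappa\big(y\cdot\nabla p_0+(n-2)p_0\big),\qquad\rho_0\dot f=\rho_1+\kappa\dv(\rho_0y).
\]
These functions are radial. They satisfy \eqref{lineq}, because
\[
\nabla\big(y\cdot\nabla p_0+(n-2)p_0\big)=-(y\cdot\nabla+n-1)(\rho_0y)=-\dv(\rho_0y)\,y .
\]
Thus $(\dot g,\kappa,W_0)$ solves \eqref{lc}. It depends on $(g,f^*,g^*)$ in a smooth tame way, and linearly on $(f^*,g^*)$.

\emph{Step 4: existence.} Take $W=W_0+X$ with $X\in\cK$. This does not affect \eqref{lc}. By \eqref{Ftame}, the terms of \eqref{la} containing $\dot g$, $\kappa$ and $W_0$ lie in $\cY_3$. By \eqref{cov} and Proposition \ref{inverse}, we can then solve \eqref{la} and \eqref{lb} for $(\xi,X)\in\cX_3\times\cK$. So $d\cP$ has a smooth tame family of right inverses.

By (H2), we can solve $\cP(\zeta,g_\infty,R,\chi)=(0,\eta_0,\eta_1,f,g)$ for all data in a $C^\infty$ neighborhood of $(A_0y,A_1y,\bar f,\bar g)$. The solution is a smooth tame function of the data. The neighborhood contains the set $\{\delta<\delta_0\}$ for suitable $s_0$ and $\delta_0$. Then $\eta=R(\id+\zeta)\circ\varphi$ is a global smooth solution, and $g_\infty$ determines $(\rho_\infty,p_\infty)$. The tame estimate for the derivative of the right inverse gives $\sup_\tau\|\eta-Ay\|_{C^2}\le C\delta$, after increasing $s_0$ and decreasing $\delta_0$.

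\emph{Step 5: decay and uniqueness.} Undoing \eqref{action}, we may assume that $\eta=\id+\zeta$ and that $(\rho_0,p_0)=(\rho_\infty,p_\infty)$. If $\zeta\in\cX_N$, then
\[
\cL_{\id}\zeta=L\zeta-\cN(\id+\zeta)\in\cY_{2N-2}.
\]
Lemma \ref{model} gives $\zeta\in\cX_{2N-2}$. Starting from $N=3$, we obtain \eqref{rate}.

Let $\eta+\omega$ be another smooth solution on $[0,T]$ with the same data. By Taylor's formula and interpolation, for some $s$,
\[
\|\cL_\eta\omega\|_0\les\|\omega\|_{C^2}^2\les\|\omega\|_0\|\omega\|_s\les\|\omega\|_0\quad\text{on }[0,T].
\]
Then \eqref{est} with $s=0$ and Gronwall's inequality give $\omega=0$. \qed

\section{Proof of Theorems \ref{unstable} and \ref{slow}}

\begin{lem}\label{limit}
Suppose that a global smooth solution, with arbitrary data, satisfies \eqref{bdd}. Then there is a $C^1$ embedding $\eta_\infty$ which maps $B$ onto a ball centered at the origin, for which $\hat\rho$ and $\hat p$ are radial, and for which
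\[
V(\eta_\infty)\le V(\eta_0)+\frac k2\int\rho_0|\eta_1|^2 .
\]
\end{lem}

\begin{proof}
By \eqref{bdd} there are $\tau_j\to\infty$ such that $\eta(\tau_j)$ converges in $C^1$ to an embedding $\eta_\infty$. By \eqref{energy}, the bound on $V$ holds and $\int_0^\infty\!\int\rho_0|\eta'|^2<\infty$. So $\eta(\tau_j+s)\to\eta_\infty$ in $L^2(\rho_0dy)$, uniformly for $s\in[0,1]$. By compactness this convergence holds in $C^1$.

Test \eqref{eq} with $\phi(\tau-\tau_j)\rho_0\xi(y)$, where $\phi\in C_c^\infty(0,1)$ and $\xi\in C^1(\bar B)$. After one integration by parts in $\tau$, the terms with time derivatives tend to zero. Hence $dV(\eta_\infty)\xi=0$.

Extend $\hat\rho$ and $\hat p$ by zero to continuous functions on $\R^n$. Taking for $\xi$ the composition of a test field on $\R^n$ with $\eta_\infty$, we find $\nabla\hat p=-\hat\rho x$. So $\hat p$ is radial and nonincreasing in $|x|$, $\hat\rho$ is radial, and $\eta_\infty(B)=\{\hat p>0\}$ is a ball.
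\end{proof}

\begin{proof}[Proof of Theorem \ref{unstable}]
First let $a=1/(\gamma-1)$. The entropy $S_0=\log(p_0\rho_0^{-\gamma})=g-\gamma f$ is continuous on $\bar B$. If \eqref{bdd} holds, then $S_0\circ\eta_\infty^{-1}$ is radial by Lemma \ref{limit}, so $S_0$ is constant on $\partial B$. This fails when $g=\bar g$ and $f=\bar f+\delta y_1$ with $\delta\ne0$.

Now let $a\ne1/(\gamma-1)$. Then $\nu\ne1/\gamma$ on $\partial B$, so $\nu\le1/\gamma$ at some interior point, where $\sigma=\sigma_0$, say. If $\bar p=P(\sigma)$, then $\nu=PP_{\sigma\sigma}/P_\sigma^2$. Subtracting a small positive multiple of $(\sigma-\sigma_0)^2$ from $\bar g$ therefore makes $\nu<1/\gamma$ at that point. Next approximate the result by a polynomial in $|y|^2$. We obtain a profile $(\rho_0,p_0)$, as close to $(\bar\rho,\bar p)$ as we wish, such that $\nu<1/\gamma$ on an open set $\mathcal O\subset B$. Its entropy $S_0$ is analytic and nonconstant in $B$.

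Choose $\phi\in C_c^\infty(\mathcal O)$ such that $\xi=p_0^{-1/\gamma}(\partial_2\phi,-\partial_1\phi,0,\dots,0)$ satisfies $y\cdot\xi\not\equiv0$. The first square in \eqref{Q3} vanishes for $\xi$, so $Q_{\id}(\xi)<0$. Take $\eta_0=\id+\delta\xi$ and $\eta_1=0$, with $\delta\neq0$ small. If a global solution satisfied \eqref{bdd}, Lemma \ref{limit} would give
\begin{equation}\label{less}
V(\eta_\infty)\le V(\eta_0)<V(\id).
\end{equation}

The function $S_0\circ\eta_\infty^{-1}$ is radial, and it is not constant on any open set. It is constant on the connected image of each sphere $\{|y|=r\}$. Hence $|\eta_\infty(y)|=h(|y|)$ for some function $h$. By invariance of domain, $\eta_\infty$ maps the ball of radius $r$ onto the ball of radius $h(r)$. The Jacobian $J=\rho_0/(\hat\rho\circ\eta_\infty)$ is radial, so $J=h_r(h/r)^{n-1}$.

Let $v=(h/r-1)y$, which is a Lipschitz field. Then $\log J\le h_r-1+(n-1)(h/r-1)=\dv v$. Therefore
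\[
\frac{J^{1-\gamma}-1}{\gamma-1}\ge-\log J\ge-\dv v,\qquad\frac{|\eta_\infty|^2-|y|^2}2\ge y\cdot v .
\]
It follows that $V(\eta_\infty)-V(\id)\ge\int(\rho_0\,y\cdot v-p_0\dv v)=0$. This contradicts \eqref{less}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slow}{\rm(i)}]
By \eqref{asym}, the set in question is the union of the relatively closed sets
\[
\mathcal S_j=\{\text{data}:\ \|\eta'(\tau)\|_0\le je^{-\tau/j}\text{ for all }\tau\},\qquad j\ge1 .
\]
Suppose that some $\mathcal S_j$ has an interior point, with solution $\eta$, and put $\alpha=1/(2j)$.

Vary $(\eta_0,\eta_1)$ along a line with parameter $s$. By Step 4 of Section 6, the solution $\eta_s$ is smooth in $s$, and $\partial_s^2\eta_s'$ is bounded uniformly in $\tau$. For $\omega=\partial_s\eta_s|_{s=0}$, Taylor's formula gives $|s|\,\|\omega'\|_0\le2je^{-2\alpha\tau}+Cs^2$. Taking $s=e^{-\alpha\tau}$, we see that every smooth solution of the linearized equation satisfies
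\begin{equation}\label{fast}
\|\omega'\|_0=O(e^{-\alpha\tau}).
\end{equation}
Undoing \eqref{action}, we may assume that $\eta=\id+\zeta$ with $(\zeta,g)\in\mathcal U$. Then $\|\zeta\|_0=O(e^{-2\alpha\tau})$. By interpolation, $\zeta=O(e^{-\alpha\tau})$ in every norm.

Consider the Friedrichs extension of $L$ on the orthogonal complement of $\cK$ in $L^2(\rho_0dy)$. Let $\mathsf P$ be its spectral projection on $[0,k\alpha/2]$, extended by zero on $\cK$. By Lemma \ref{gap} and \eqref{coercive}, $\mathsf P\ne0$. Fix a smooth field $\omega_*$ with $\mathsf P\omega_*\ne0$.

For $\tau_1>0$, let $\omega$ solve $\cL_\eta\omega=0$ on $[0,\infty)$ with $(\omega,\omega')(\tau_1)=(\omega_*,0)$. By Proposition \ref{en}, $\omega$ is bounded in every norm on $[\tau_1,\infty)$, independently of $\tau_1$. So in the norm of $L^2(\rho_0dy)$, $v=\mathsf P\omega$ satisfies
\[
\|\ve v''+\mu v'\|\le\frac{k\alpha}2\|v\|+C_1e^{-\alpha\tau}\quad\text{for }\tau\ge\tau_1,
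\]
with $C_1$ independent of $\tau_1$.

By \eqref{fast}, $K=\sup_{\tau\ge\tau_1}e^{\alpha\tau}\|v'\|$ is finite. By Proposition \ref{inverse}, $\omega$ converges to an element of $\cK$. So $v\to0$, and $\|v\|\le Ke^{-\alpha\tau}/\alpha$. Since $v'(\tau_1)=0$, \eqref{relax} gives $K\le K/2+C_1/k$. Thus
\[
\|\mathsf P\omega_*\|=\|v(\tau_1)\|\le\frac{2C_1}{k\alpha}e^{-\alpha\tau_1}.
\]
Letting $\tau_1\to\infty$, we reach a contradiction. So each $\mathcal S_j$ is nowhere dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slow}{\rm(ii)}]
Suppose that $\|\eta-\id\|_{C^1}\le c_0$ for $0\le\tau\le T$. Let $\bar V$ be the energy for $\delta=0$, and write $\bar p=K\bar\rho^\gamma$. In terms of the corresponding Eulerian density,
\[
\bar V=\int_{\R^n}\Big(\frac12\hat\rho|x|^2+\frac{K\hat\rho^\gamma}{\gamma-1}\Big)dx .
\]
This is convex in $\hat\rho$. Its derivative at $\bar\rho$ is $(|x|^2+\sigma_+)/2$, which is at least $1/2$, with equality on $B$. Since the mass is fixed, $\bar V(\eta)\ge\bar V(\id)$. As $V=\bar V+O(\delta)$, \eqref{energy} gives
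\begin{equation}\label{small}
\sup_{[0,T]}\ve\int\rho_0|\eta'|^2+\int_0^T\!\!\int\rho_0|\eta'|^2\les\delta .
\end{equation}

Because $\psi$ is not radial, $|y|^2\nabla\psi$ is not curl free. So there is $X\in C_c^\infty(B;\R^n)$ with
\[
\dv(\bar\rho X)=0,\qquad\kappa:=\frac12\int\bar\rho|y|^2X\cdot\nabla\psi>0 .
\]
Relabeling by the flow of $X$ preserves $(\bar\rho,\bar p)$, and hence the second term of $V$. Thus, for $\xi=X\cdot\nabla\eta$ and $c_0$ small,
\[
\int\rho_0(\ve\eta''+\mu\eta')\cdot\xi=-dV(\eta)\xi=\frac\delta2\int\bar\rho|\eta|^2X\cdot\nabla\psi\ge\frac{\kappa\delta}2 .
\]
The left side equals
\[
\frac d{d\tau}\Big(\ve\int\rho_0\eta'\cdot\xi\Big)+(\mu-\ve')\int\rho_0\eta'\cdot\xi+\frac\ve2\int|\eta'|^2\dv(\rho_0X).
\]
Integrating over $[0,T]$ and using \eqref{small}, we get $\delta T\les\sqrt\delta+\sqrt{\delta T}+\delta$. Hence $T\les1/\delta$, and \eqref{asym} completes the proof.
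\end{proof}

\begin{thebibliography}{99}

\bibitem{BMN} Banihashemi, S. A., Mohammadkhani, S., Nguyen, H. Q.: Sharp stability and instability of stratified steady states for the incompressible porous media equation, arXiv:2609.37397.

\bibitem{Ba} Barenblatt, G.: On one class of solutions of the one-dimensional problem of non-stationary filtration of a gas in a porous medium, {\it Prikl. Mat. Mekh.} {\bf 17}, 739--742 (1953).

\bibitem{CCL} Castro, A., C\'ordoba, D., Lear, D.: Global existence of quasi-stratified solutions for the confined IPM equation, {\it Arch. Ration. Mech. Anal.} {\bf 232}, 437--471 (2019).

\bibitem{CS} Coutand, D., Shkoller, S.: Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, {\it Arch. Ration. Mech. Anal.} {\bf 206}, 515--616 (2012).

\bibitem{DX} Dai, F., Xu, Y.: {\it Approximation Theory and Harmonic Analysis on Spheres and Balls}, Springer (2013).

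\bibitem{DY} Deng, S., Yang, X.: Stabilities of background perturbations for compressible adiabatic flows through porous media in 3-D, arXiv:2610.20031.

\bibitem{El} Elgindi, T. M.: On the asymptotic stability of stationary solutions of the inviscid incompressible porous medium equation, {\it Arch. Ration. Mech. Anal.} {\bf 225}, 573--599 (2017).

\bibitem{HJ} Had\v zi\'c, M., Jang, J.: Expanding large global solutions of the equations of compressible fluid mechanics, {\it Invent. Math.} {\bf 214}, 1205--1266 (2018).

\bibitem{Ha} Hamilton, R. S.: The inverse function theorem of Nash and Moser, {\it Bull. Amer. Math. Soc.} {\bf 7}, 65--222 (1982).

\bibitem{HS} Hsiao, L., Serre, D.: Global existence of solutions for the system of compressible adiabatic flow through porous media, {\it SIAM J. Math. Anal.} {\bf 27}, 70--77 (1996).

\bibitem{JM} Jang, J., Masmoudi, N.: Well-posedness of compressible Euler equations in a physical vacuum, {\it Comm. Pure Appl. Math.} {\bf 68}, 61--111 (2015).

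\bibitem{KY} Kiselev, A., Yao, Y.: Small scale formations in the incompressible porous media equation, arXiv:2102.05213.

\bibitem{Le} Lebovitz, N. R.: On Schwarzschild's criterion for the stability of gaseous masses, {\it Astrophys. J.} {\bf 142}, 229--242 (1965).

\bibitem{Li} Lindblad, H.: Well posedness for the motion of a compressible liquid with free surface boundary, {\it Comm. Math. Phys.} {\bf 260}, 319--392 (2005).

\bibitem{Liu} Liu, T.-P.: Compressible flow with damping and vacuum, {\it Japan J. Indust. Appl. Math.} {\bf 13}, 25--32 (1996).

\bibitem{LZ} Luo, T., Zeng, H.: Global existence of smooth solutions and convergence to Barenblatt solutions for the physical vacuum free boundary problem of compressible Euler equations with damping, {\it Comm. Pure Appl. Math.} {\bf 69}, 1354--1396 (2016).

\bibitem{Ma} Makino, T.: An application of the Nash--Moser theorem to the vacuum boundary problem of gaseous stars, arXiv:1603.00569.

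\bibitem{Pan} Pan, R.: Darcy's law as long-time limit of adiabatic porous media flow, {\it J. Differential Equations} {\bf 220}, 121--146 (2006).

\bibitem{Park} Park, J.: Stability analysis of the incompressible porous media equation and the Stokes transport system via energy structure, arXiv:2403.14187.

\bibitem{RHJ} Rickard, C., Had\v zi\'c, M., Jang, J.: Global existence of the nonisentropic compressible Euler equations with vacuum boundary surrounding a variable entropy state, arXiv:1907.01065.

\bibitem{Se} Seis, C.: Long-time asymptotics for the porous medium equation: the spectrum of the linearized operator, {\it J. Differential Equations} {\bf 256}, 1191--1223 (2014).

\bibitem{ShS} Shkoller, S., Sideris, T.: Global existence of near-affine solutions to the compressible Euler equations, arXiv:1710.08368.

\bibitem{Si} Sideris, T.: Global existence and asymptotic behavior of affine motion of 3D ideal fluids surrounded by vacuum, {\it Arch. Ration. Mech. Anal.} {\bf 225}, 141--176 (2017).

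\bibitem{WTH} Wu, G., Tan, Z., Huang, J.: Global existence and large time behavior for the system of compressible adiabatic flow through porous media in $\R^3$, arXiv:1211.1613.

\bibitem{Z17} Zeng, H.: Global resolution of the physical vacuum singularity for three-dimensional isentropic inviscid flows with damping in spherically symmetric motions, {\it Arch. Ration. Mech. Anal.} {\bf 226}, 33--82 (2017).

\bibitem{Z21} Zeng, H.: Almost global solutions to the three-dimensional isentropic inviscid flows with damping in a physical vacuum around Barenlatt solutions, {\it Arch. Ration. Mech. Anal.} {\bf 239}, 553--597 (2021).

\bibitem{Z25} Zeng, H.: Global existence and asymptotic equivalence to Barenblatt-type solutions for the physical vacuum free boundary problem of damped compressible Euler equations in M-D, arXiv:2511.03191.

\end{thebibliography}
\end{document}
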